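\documentclass[a4paper,11pt]{amsart}
\usepackage{a4wide,amssymb,esint}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CA}{\mathcal A}
\newcommand{\CB}{\mathcal B}
\newcommand{\tu}{\widetilde u}
\newcommand{\tom}{\widetilde\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\ddiv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[Truncation of $\CA$-free fields]
{Sharp $L^\infty$ and Lipschitz truncation under constant-rank
differential constraints by local equilibration}
\author{Claude}
\date{Autonomous unpublished manuscript}

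\begin{document}

\begin{abstract}
Let $\CA$ be a homogeneous differential operator with constant coefficients and
constant rank. We show that an integrable solution of $\CA u=0$ can be turned into a
bounded solution by changing it only on a small set, around the region where it is
large. This proves a conjecture of Behn, Gmeineder and Schiffer, under a weaker
assumption than the conjectured one. The truncation exceeds the prescribed level by a
factor arbitrarily close to one. It also applies to derivatives of any order and to any
compact convex target set, which extends M\"uller's sharp version of Zhang's theorem
from gradients to all constant-rank constraints. The proof is a patchwise
reconstruction resembling that of equilibrated error estimators for Maxwell's equations. We
also show that such a reconstruction exists only if $\CA$ has constant rank.
\end{abstract}

\maketitle

\section{Introduction}

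We study fields $u$ defined on an open set $\Omega\subset\R^n$ and subject to a linear
differential constraint
\begin{equation}
\label{eq_constraint}
\CA u:=\sum_{|\alpha|=k}A_\alpha\partial^\alpha u=0 .
\end{equation}
Such fields are called $\CA$-free. Gradients, magnetic inductions, equilibrated
stresses and linearized strains are examples, and \eqref{eq_constraint} is the usual
framework of compensated compactness \cite{FM,Murat}. Suppose that an $\CA$-free field
exceeds a level $\lambda$ only on a small set. The truncation problem asks for a
bounded $\CA$-free field that coincides with it outside a comparably small set. Simply
cutting off the large values destroys the constraint.

For gradients, the answer is the Lipschitz truncation of Liu \cite{Liu} and Acerbi and
Fusco \cite{AF}. Zhang \cite{Zhang} used it to show that gradients approaching a
compact set in the mean can be replaced by uniformly bounded ones. M\"uller
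\cite{Muller} proved that, if the set is convex, they can even be made to approach it
uniformly. These results are basic tools in the study of quasiconvex hulls and Young
measures.

Other constraints have been treated one at a time. Lipschitz truncations of
divergence-free fields are constructed in \cite{BDF,BDS}. Schiffer \cite{Schiffer}
obtained an $L^\infty$ truncation of closed differential forms. Behn, Gmeineder and
Schiffer \cite{BGS} did the same for symmetric divergence-free tensors in three
dimensions, which answered a question of Conti, M\"uller and Ortiz \cite{CMO}. They
conjectured that the $L^\infty$ truncation of periodic $L^1$ fields exists for all
operators whose symbol has constant rank on $\mathbb C^n\setminus\{0\}$. M\"uller's
theorem was extended by Gallenm\"uller \cite{Gallenmuller} to fields $u=\CB v$ with
$\CB$ of order one or two, under an additional uniform bound on the highest derivatives
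of $v$. We are not aware of a general result of either kind.

The general case raises two difficulties. (i) The projection onto $\CA$-free fields is
a singular integral. It is nonlocal and, in general, unbounded on $L^1$ and $L^\infty$.
For the same reason, a bound on $u$ does not control all the highest derivatives of a
potential, so one cannot just truncate the potential. The works \cite{Schiffer,BGS}
avoid this through explicit formulas tailored to the operator. (ii) Staying close to a
convex set calls for averages with nonnegative weights. The local averages that we can
make compatible with a general constraint have vanishing second moments, so their
weights change sign.

Our construction resembles the equilibration procedure used by Chaumont-Frelet \cite{CF} to
estimate finite element errors for Maxwell's equations, which builds on \cite{BS,CFV}.
There, a divergence-free current $G=\curl H$ is split over the vertex patches of a mesh,
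with hat functions $\psi^a$, according to
\begin{equation}
\label{eq_maxwell_splitting}
G^a:=\curl(\psi^aH)=\psi^aG+\theta^a,
\qquad
\theta^a:=\nabla\psi^a\times H,
\qquad
\sum_a\theta^a=0 .
\end{equation}
Each piece is local and satisfies the constraint exactly, and the corrections
$\theta^a$ cancel in the sum. The method of \cite{CF} keeps these two properties when
the exact $H$ is not available and only patchwise constructions are allowed.

We use a similar splitting for \eqref{eq_constraint}. The mesh becomes a Whitney covering
of the set where $u$ is large, the curl becomes a potential operator for $\CA$, and $H$
is replaced by one local potential per patch. We then subtract all the pieces from $u$.
Neighbouring potentials have the same singularities, so the singular parts of the
corrections cancel, and what remains is a smooth local average of $u$. This resolves
(i). For (ii), we construct averages whose negative part is arbitrarily small.

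Assume that the symbol of $\CA$ has constant rank on $\R^n\setminus\{0\}$. In its
simplest form, our main result says that for all $\eps,\lambda>0$ and every $\CA$-free
$u\in L^1(\R^n)$, there is an $\CA$-free $\tu$ with
\begin{equation}
\label{eq_intro}
\|\tu\|_{L^\infty}\le(1+\eps)\lambda,
\qquad
\lambda\,|\{u\neq\tu\}|+\|u-\tu\|_{L^1}\le C(\CA,\eps)\int_{\{|u|>\lambda\}}|u| .
\end{equation}
The same holds for periodic fields, which proves the conjecture of \cite{BGS}. In
\eqref{eq_intro}, $u$ may be replaced by $\nabla^mu$ and the ball of radius $\lambda$
by any compact convex set. There are also versions for arbitrary open sets and for
potentials of any order.

Section~\ref{sec_settings} fixes the notation and prepares the tools. The construction
and the results are stated in Section~\ref{sec_main}. Sections~\ref{sec_equilibration},
\ref{sec_pointwise} and~\ref{sec_necessity} contain the proofs, and
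Section~\ref{sec_examples} gives examples.

\section{Settings}
\label{sec_settings}

\subsection{Differential constraint}

Let $n\ge2$ and $k\ge1$, and let $V$ and $W$ be real Euclidean spaces of finite
dimension. The coefficients in \eqref{eq_constraint} are linear maps $A_\alpha:V\to W$,
not all zero, and the equation is understood in the sense of distributions. The symbol
of $\CA$ is $A(\xi):=\sum_{|\alpha|=k}A_\alpha\xi^\alpha$. We say that $\CA$ has
\emph{constant rank} if the rank of $A(\xi)$ is the same for all
$\xi\in\R^n\setminus\{0\}$. This is assumed throughout, except in
Theorem~\ref{thm_necessity}, its proof, and Section~\ref{sec_nonconstant}.

\subsection{Domain and functional spaces}

We fix an integer $m\ge0$ and a tolerance $\eps\in(0,1)$. The derivative $\nabla^mu$
takes its values in the space $V_m$ of symmetric $m$-linear maps from $\R^n$ to $V$,
with $V_0=V$.

The set $\Omega\subset\R^n$ is open and otherwise arbitrary. If $\Omega=\R^n$, we set
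$\dist(x,\partial\Omega)^{-n}:=0$. In the \emph{periodic setting}, $\Omega=\R^n$ and
all fields are $\Z^n$-periodic. Integrals, norms and measures of periodic objects are
then taken over the unit cell, while averages over balls keep their usual meaning.

\subsection{Hidden constants}

We write $a\lesssim b$ if $a\le Cb$, where $C$ depends only on $n$, $\CA$, $m$, $\eps$,
and on the Lebesgue exponent $q$ when one appears. Constants named $C$ or $C_1$ have
the same dependence.

\subsection{Maximal function and Poincar\'e inequality}

For $0\le f\in L^1_\loc(\R^n)$, let $Mf(x)$ be the supremum of the averages of $f$ over
the open balls containing $x$. The sets $\{Mf>\lambda\}$ are open, $f\le Mf$ almost
everywhere, and
\begin{equation}
\label{eq_weak}
|\{Mf>2\lambda\}|\lesssim\frac1\lambda\int_{\{f>\lambda\}}f ,
\end{equation}
see \cite[Chapter I]{Stein}. The estimate also holds in the periodic setting.

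Let $B$ be a ball of radius $r$, $u\in W^{m,1}(B)$ and $\kappa\in V_m$. Let $\pi$ be the
polynomial of degree at most $m$ such that $\nabla^m\pi=\kappa$ and $\nabla^b(u-\pi)$
has zero mean on $B$ for $b<m$. Iterating the Poincar\'e inequality gives
\begin{equation}
\label{eq_poincare}
\|\nabla^b(u-\pi)\|_{L^q(B)}\lesssim r^{m-b}\|\nabla^mu-\kappa\|_{L^q(B)},
\qquad 0\le b\le m,\quad 1\le q<\infty .
\end{equation}

\subsection{Whitney patches and partition of unity}
\label{sec_whitney}

Let $O\subsetneq\R^n$ be open and nonempty, and let $d(x):=\dist(x,\R^n\setminus O)$.
By \cite[Chapter VI]{Stein}, $O$ is a union of dyadic cubes with disjoint interiors
whose distance to $\R^n\setminus O$ is between one and four times their diameter. We
cut each of them into $8^n$ equal cubes, and denote the centres and diameters of the
resulting cubes by $x_i$ and $\ell_i$. The patches and extended patches are
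\[
\omega_i:=B(x_i,\ell_i),\qquad \tom_i:=B(x_i,2\ell_i).
\]
Since $8\ell_i\le d(x_i)\le40\ell_i$ and the ratios $\ell_i/\ell_j$ are powers of two,
we have
\begin{equation}
\label{eq_whitney}
6\ell_i\le d\le42\ell_i\ \text{ on }\tom_i,
\qquad
\ell_i/\ell_j\in\{\tfrac14,\tfrac12,1,2,4\}\ \text{ if }\tom_i\cap\tom_j\neq\emptyset .
\end{equation}
In particular, each extended patch meets a number of others that is bounded in terms of
$n$. We fix functions $0\le\psi_i\in C_c^\infty(\omega_i)$ with
\begin{equation}
\label{eq_partition}
\sum_i\psi_i=1\ \text{ in }O,
\qquad
|\nabla^a\psi_i|\le C(n,a)\,\ell_i^{-a}\ \text{ for all }a\ge0 .
\end{equation}
If $O$ is periodic, these families are chosen invariant under $\Z^n$.

\subsection{Potential operator}

The next lemma is the Cayley--Hamilton construction of Decell \cite{Decell}, which
Rai\c t\u a \cite{Raita} used to obtain potentials for constant-rank operators.

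\begin{lemma}[Potential operator]
\label{lem_algebra}
There exist a scalar polynomial $p$ and a symmetric matrix polynomial $P$, both
homogeneous of the same degree $s\ge2k$, and a matrix polynomial $Q$, homogeneous of
degree $s-k$, such that
\begin{equation}
\label{eq_algebra}
p(\xi)>0\ \text{ for }\xi\in\R^n\setminus\{0\},
\qquad AP=0,\qquad P=pI+QA .
\end{equation}
\end{lemma}

\begin{proof}
Let $\varrho\ge1$ be the rank. For $\xi\ne0$, the matrix $N(\xi):=A(\xi)^TA(\xi)$ has
exactly $\varrho$ positive eigenvalues $\mu_1,\dots,\mu_\varrho$, and the others are
zero. Their $j$th elementary symmetric function $e_j(\xi)$ is, up to sign, a
coefficient of the characteristic polynomial of $N(\xi)$. It is therefore a homogeneous
polynomial of degree $2kj$. Set $s:=2k\varrho$, $p:=e_\varrho$ and
\[
P:=\prod_{j=1}^\varrho(\mu_jI-N)=\sum_{j=0}^\varrho(-1)^je_{\varrho-j}N^j .
\]
The product shows that $P/p$ is the orthogonal projection onto $\ker N=\ker A$, so that
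$AP=0$. The sum shows that $P=pI+QA$ with
$Q:=\sum_{j\ge1}(-1)^je_{\varrho-j}N^{j-1}A^T$.
\end{proof}

Replacing $\xi$ by $\partial$, we see that $p(\partial)$ is elliptic, that
$P(\partial)v$ is $\CA$-free for every $v$, and that $P(\partial)v=p(\partial)v$
whenever $v$ is $\CA$-free. Sections~\ref{sec_equilibration} and~\ref{sec_pointwise}
use $\CA$ only through these three facts.

\subsection{Parametrix}

We invert $p(\partial)$ locally, up to an averaging operator that is almost positive.

\begin{lemma}[Almost positive parametrix]
\label{lem_parametrix}
There exist $E\in W^{s-1,1}(\R^n)$ and $\varphi\in C^\infty(\R^n)$, both compactly
supported in $B(0,1)$, such that
\begin{enumerate}
\item[(a)] $p(\partial)E=\delta_0-\varphi$;
\item[(b)] $E*\pi=0$ and $\varphi*\pi=\pi$ for all polynomials $\pi$ of degree at most $m$;
\item[(c)] $\varphi=\rho+\sigma$, where $\rho,\sigma\in C_c^\infty(B(0,1))$ satisfy
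$\rho\ge0$, $\int\rho=1$, $\int\sigma=0$ and $\|\sigma\|_{L^1}\le\eps/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \cite[Theorem 7.1.20]{Hormander}, $p(\partial)$ has a fundamental solution
$F=F_0+F_1\log|x|$. Here $F_0$ is homogeneous of degree $s-n$ and smooth away from the
origin, and $F_1$ is a homogeneous polynomial of degree $s-n$, which is zero if $s<n$.
We may take $F$ real. This form shows that $F\in W^{s-1,1}_\loc(\R^n)$.

Let $\eta\in C_c^\infty(B(0,1/2))$ be equal to one near the origin. Choose
$\zeta\in C_c^\infty(B(0,1/2))$ with the same moments as $\eta F$ up to order $m$, and
set $E^0:=\eta F-\zeta$. Then $E^0*\pi=0$ for polynomials of degree at most $m$, and
$\varphi^0:=\delta_0-p(\partial)E^0$ belongs to $C_c^\infty(B(0,1/2))$.

Let $0\le\rho\in C_c^\infty(B(0,r))$ have integral one, with $r<1/2$, and define
\[
E:=E^0-\rho*E^0,\qquad \sigma:=\varphi^0-\rho*\varphi^0,\qquad \varphi:=\rho+\sigma .
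\]
Then $p(\partial)E=(\delta_0-\varphi^0)*(\delta_0-\rho)=\delta_0-\varphi$, which is (a).
We have $E*\pi=E^0*(\pi-\rho*\pi)=0$, and applying $p(\partial)$ gives
$\varphi*\pi=\pi$. Finally, $\int\sigma=0$ and
$\|\sigma\|_{L^1}\le r\|\nabla\varphi^0\|_{L^1}$, so (c) holds for $r$ small enough.
\end{proof}

We fix such a pair. For $h>0$, we set $E_h:=h^{s-n}E(\cdot/h)$ and
$\varphi_h:=h^{-n}\varphi(\cdot/h)$, and we rescale $\rho$ and $\sigma$ like $\varphi$.
Property (b) is preserved, and
\begin{equation}
\label{eq_scaling}
p(\partial)E_h=\delta_0-\varphi_h,
\qquad
\|\nabla^bE_h\|_{L^1}\lesssim h^{s-b}\quad(0\le b\le s-1).
\end{equation}
Since $p(\partial)(E_h-E)=\varphi-\varphi_h$ is smooth, elliptic regularity gives
\begin{equation}
\label{eq_smooth_difference}
E_h-E\in C_c^\infty(\R^n)\qquad\text{for all }h>0 .
\end{equation}

\section{Main results}
\label{sec_main}

\subsection{Truncation}

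We begin with the general statement.

\begin{theorem}[Truncation]
\label{thm_truncation}
Let $K\subset V_m$ be nonempty, compact and convex, let $\lambda>0$, and let
$u\in W^{m,1}_\loc(\Omega)$ be $\CA$-free. Set $f:=\dist(\nabla^mu,K)$ in $\Omega$ and
$f:=0$ elsewhere, and define
\[
e:=\int_{\{f>\lambda\}}f,
\qquad
O:=\{x\in\Omega\ |\ Mf(x)>2\lambda\}.
\]
Assume that $e<\infty$ and, in the periodic setting, that $O\neq\R^n$. Then there is an
$\CA$-free field $\tu\in W^{m,1}_\loc(\Omega)$ such that
\begin{subequations}
\label{eq_truncation}
\begin{gather}
\label{eq_lusin}
\tu=u\ \text{ a.e. in }\Omega\setminus O,\qquad |O|\lesssim e/\lambda,
\\
\label{eq_uniform}
\dist(\nabla^m\tu(x),K)\le\eps\diam K+C\big(\lambda+e\,\dist(x,\partial\Omega)^{-n}\big)
\ \text{ for a.e. }x\in\Omega,
\\
\label{eq_Lq}
\|\nabla^m(u-\tu)\|_{L^q(\Omega)}\lesssim\|f+\diam K\|_{L^q(O)},\qquad1\le q<\infty .
\end{gather}
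\end{subequations}
The extension of $u-\tu$ by zero belongs to $W^{m,1}_\loc(\R^n)$ and is $\CA$-free in
$\R^n$. In the periodic setting, $\tu$ is periodic and has the same mean as $u$.
\end{theorem}

Taking for $K$ a ball gives the following. The periodic case with $m=0$ and $q=1$
contains the conjecture of \cite{BGS}, and $m=1$ is a Lipschitz truncation.

\begin{corollary}[$W^{m,\infty}$ truncation]
\label{cor_ball}
Let $\Omega=\R^n$, in the periodic setting or not, and let $1\le q<\infty$. Let
$u\in W^{m,1}_\loc(\R^n)$ be $\CA$-free with $\nabla^mu\in L^q$. For every $\lambda>0$,
there is an $\CA$-free $\tu$ such that $\|\nabla^m\tu\|_{L^\infty}\le(1+\eps)\lambda$ and
\[
\lambda^q\,|\{u\ne\tu\}|+\|\nabla^m(u-\tu)\|_{L^q}^q
\lesssim\int_{\{|\nabla^mu|>\lambda\}}|\nabla^mu|^q .
\]
\end{corollary}

Next, we extend M\"uller's theorem \cite{Muller}.

\begin{corollary}[From mean to uniform convergence]
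\label{cor_muller}
Let $K\subset V_m$ be nonempty, compact and convex. Let $u_j\in W^{m,1}_\loc(\Omega)$ be
$\CA$-free with $\int_\Omega\dist(\nabla^mu_j,K)\to0$. Then there are $\CA$-free fields
$\tu_j$ such that
\[
|\{u_j\neq\tu_j\}|+\|\nabla^m(u_j-\tu_j)\|_{L^1(\Omega)}\to0,
\qquad
\dist(\nabla^m\tu_j,K)\to0\ \text{ in }L^\infty_\loc(\Omega).
\]
If $\Omega=\R^n$, the last convergence holds in $L^\infty$. In the periodic setting,
$\tu_j$ is periodic and has the same mean as $u_j$.
\end{corollary}

For $z\in V$, let $\mathcal S(z)$ be the set of smooth periodic $\CA$-free fields with
mean $z$. A continuous function $g:V\to\R$ is $\CA$-quasiconvex \cite{FM} if
$g(z)\le\int g(w)$ for all $z\in V$ and $w\in\mathcal S(z)$. For a nonempty compact set
$K\subset V$, not necessarily convex, and $1\le q<\infty$, we consider the hulls
\[
K^{(q)}:=\Big\{z\in V\ \Big|\ \inf_{w\in\mathcal S(z)}\int\dist(w,K)^q=0\Big\}.
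\]

\begin{corollary}[Quasiconvex hulls]
\label{cor_hull}
If $z\in K^{(1)}$, there are $w_j\in\mathcal S(z)$ with $\int\dist(w_j,K)\to0$ and
$\|\dist(w_j,\conv K)\|_{L^\infty}\to0$. Hence $K^{(q)}$ does not depend on
$q\in[1,\infty)$, and $g\le\max_Kg$ on $K^{(1)}$ for every continuous
$\CA$-quasiconvex $g$, regardless of its growth.
\end{corollary}

Finally, the truncation can be performed on potentials.

\begin{corollary}[Truncation of potentials]
\label{cor_potential}
Let $\CB$ be a homogeneous constant-coefficient operator of constant rank and of any
order, with values in $V$. Let $v\in L^1_\loc(\Omega)$ with
$u:=\CB v\in L^1_\loc(\Omega)$. Take $m=0$, and let $K,\lambda,f,e$ and $O$ be as in
Theorem~\ref{thm_truncation}. Then there is $\widetilde v\in L^1_\loc(\Omega)$ such that
$\widetilde v=v$ a.e. in $\Omega\setminus O$ and $\tu:=\CB\widetilde v$ satisfies
\eqref{eq_truncation}, with constants depending on $\CB$ instead of $\CA$.
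\end{corollary}

\subsection{Local reconstruction}
\label{sec_reconstruction}

We now describe $\tu$. Let $O\subsetneq\R^n$ be any nonempty open set, with the patches
of Section~\ref{sec_whitney}. Let $u\in W^{m,1}_\loc(O)$ be $\CA$-free in $O$, and
assume that $\nabla^mu$ is integrable on the bounded subsets of $O$.

\subsubsection{Local potentials}

We fix a parameter $t\in(0,1/4]$, set $h_i:=t\ell_i$, and abbreviate $E_i:=E_{h_i}$ and
$\varphi_i:=\varphi_{h_i}$. The local potential is
\begin{equation}
\label{eq_H}
H_i:=E_i*u .
\end{equation}
If $\omega_i\cap\omega_j\neq\emptyset$, then $h_i\le4h_j\le\ell_j$. Thus $H_i$ is
defined on $\omega_j$, where it only involves the values of $u$ in $\tom_j$. Since
$H_i$ is $\CA$-free there, \eqref{eq_algebra} and \eqref{eq_scaling} give
\begin{equation}
\label{eq_PH}
P(\partial)H_i=p(\partial)H_i=u-\varphi_i*u\quad\text{ in }\omega_j .
\end{equation}

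\subsubsection{Patchwise contributions}

As in \eqref{eq_maxwell_splitting}, we cut off the potential and not the field. We set
\begin{equation}
\label{eq_Gi}
G_i:=P(\partial)(\psi_iH_i),
\end{equation}
extended by zero outside $\omega_i$. With $P_\alpha:=\partial_\xi^\alpha P/\alpha!$,
the Leibniz rule and \eqref{eq_PH} give
\begin{equation}
\label{eq_Gi_expanded}
G_i=\psi_i(u-\varphi_i*u)+\theta_i,
\qquad
\theta_i:=\sum_{1\le|\alpha|\le s}\partial^\alpha\psi_i\,P_\alpha(\partial)H_i .
\end{equation}
The corrections $\theta_i$ are unbounded in general. They would add up to zero if all
the $H_i$ were equal, and by \eqref{eq_smooth_difference} the $H_i$ only differ by
smooth functions. We therefore define
\begin{equation}
\label{eq_tu}
G:=\sum_iG_i,\qquad \tu:=u-G .
\end{equation}

\subsubsection{Properties of the reconstruction}

The map $u\mapsto\tu$ is linear and does not involve any target set.

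\begin{theorem}[Equilibrated reconstruction]
\label{thm_reconstruction}
The series $G$ converges in $W^{m,1}_\loc(\R^n)$. Its sum is $\CA$-free in $\R^n$ and
vanishes a.e. outside $O$, together with its derivatives up to order $m$. For all
$\kappa\in V_m$ and $1\le q<\infty$,
\begin{equation}
\label{eq_G_Lq}
\|\nabla^mG\|_{L^q(\R^n)}\lesssim\|\nabla^mu-\kappa\|_{L^q(O)} .
\end{equation}
If $u$ and $O$ are periodic, then $G$ is periodic with zero mean, and \eqref{eq_G_Lq}
holds in the periodic setting.

The field $\tu$ is smooth in $O$. For a suitable $t$, depending only on $n$, $\CA$, $m$
and $\eps$, we have
\begin{equation}
\label{eq_pointwise}
\dist(\nabla^m\tu(x),K)\le\eps\diam K+C\fint_{B(x,d(x)/2)}\dist(\nabla^mu,K)
\end{equation}
for all $x\in O$ and all nonempty compact convex sets $K\subset V_m$.
\end{theorem}

\subsection{Necessity of the constant rank condition}

The class of operators in Theorem~\ref{thm_reconstruction} cannot be enlarged.

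\begin{theorem}[Characterization]
\label{thm_necessity}
For an arbitrary operator of the form \eqref{eq_constraint}, the following are
equivalent.
\begin{enumerate}
\item[(a)] $\CA$ has constant rank.
\item[(b)] There is a constant $C$ such that, for every nonempty open set
$O\subsetneq\R^n$ and every $\CA$-free $u\in L^1_\loc(\R^n)$, there is an $\CA$-free
$\tu\in L^1_\loc(\R^n)$ with $\tu=u$ a.e. outside $O$ and
\[
|\tu(x)|\le C\fint_{B(x,d(x)/2)}|u|\qquad\text{for a.e. }x\in O .
\]
\end{enumerate}
\end{theorem}

\subsection{Remarks}

(i) Constant rank over $\mathbb C$, as assumed in the conjecture of \cite{BGS}, is
strictly stronger than our hypothesis. For instance, $\Delta\ddiv$ has constant rank
over $\R$ but not over $\mathbb C$.

(ii) If one only asks for a bounded $\CA$-free field that is close to $u$ in $L^1$, with
an unspecified constant in place of $1+\eps$, the question is one of $K$-closedness in
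interpolation theory. It can be approached by Bourgain's method \cite{Bourgain,KK}, and
this weaker statement is enough for the last sentence of Corollary~\ref{cor_hull}. That
method applies singular integrals globally and does not control the set $\{u\ne\tu\}$.

(iii) Suppose that an equi-integrable sequence of periodic $\CA$-free fields generates a
Young measure supported in a compact set $K$. Its distance to $K$ then tends to zero in
$L^1$. By Corollary~\ref{cor_muller}, the same Young measure is generated by $\CA$-free
fields that approach $\conv K$ uniformly.

(iv) The splitting \eqref{eq_Gi_expanded} parallels that of \cite{CF,CFV}, but the
cancellation is obtained differently. There, further local problems make the
corrections sum to zero exactly. Here, their sum only needs to be smooth and small.
Truncated fundamental solutions are classical, local corrections on Whitney cubes
appear in \cite{BDF}, and averaging at a variable scale is used in \cite{Muller}.

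(v) Theorem~\ref{thm_necessity} is in the spirit of \cite{GR}, where constant rank is
shown to be necessary for certain $L^p$ estimates. It concerns the local statement
only, see Section~\ref{sec_nonconstant}. We do not determine which operators of
non-constant rank admit a global truncation. Nor do we address M\"uller's question
\cite{Muller} of whether $K$ may be quasiconvex instead of convex.

\section{Equilibration}
\label{sec_equilibration}

In this section, we prove the first part of Theorem~\ref{thm_reconstruction}. Here and
in Lemma~\ref{lem_cancellation}, the constants do not depend on $t$.

\begin{lemma}[Patchwise contributions]
\label{lem_local}
The field $G_i$ belongs to $W^{m,1}(\R^n)$, is compactly supported in $\omega_i$, and
satisfies $\CA G_i=0$ and $\int G_i=0$. For $\kappa\in V_m$, $0\le b\le m$ and
$1\le q<\infty$,
\begin{equation}
\label{eq_local}
\|\nabla^bG_i\|_{L^q(\R^n)}\lesssim\ell_i^{m-b}\|\nabla^mu-\kappa\|_{L^q(\tom_i)} .
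\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq_Gi}, $G_i$ is obtained by applying $P(\partial)$ to a function compactly
supported in $\omega_i$. This gives the support property, the zero integral and, since
$AP=0$, the constraint.

Let $\pi$ be the polynomial of \eqref{eq_poincare} for the ball $\tom_i$, and set
$w:=u-\pi$. By Lemma~\ref{lem_parametrix}(b), the right-hand side of
\eqref{eq_Gi_expanded} does not change if $u$ is replaced by $w$. Thus
\[
G_i=\psi_i(w-\varphi_i*w)+\sum_{1\le|\alpha|\le s}\partial^\alpha\psi_i\,
\big(P_\alpha(\partial)E_i\big)*w .
\]
The operator $P_\alpha(\partial)$ is homogeneous of order $s-|\alpha|\le s-1$, so
\eqref{eq_scaling} yields
\[
\|P_\alpha(\partial)E_i\|_{L^1}\lesssim h_i^{|\alpha|}\le\ell_i^{|\alpha|} .
\]
We also have $\|\varphi_i\|_{L^1}\lesssim1$. We differentiate $b$ times, letting each
derivative fall on $\psi_i$ or on $w$. Young's inequality and \eqref{eq_partition} give
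\[
\|\nabla^bG_i\|_{L^q(\R^n)}\lesssim\sum_{a=0}^b\ell_i^{a-b}\|\nabla^aw\|_{L^q(\tom_i)},
\]
and \eqref{eq_local} follows from \eqref{eq_poincare}.
\end{proof}

\begin{proof}[Proof of the first part of Theorem~\ref{thm_reconstruction}]
Let $B$ be a ball. If $\omega_i$ meets $B$, then $6\ell_i\le\sup_Bd$ by
\eqref{eq_whitney}. The corresponding $\tom_i$ therefore have bounded radii and lie in a
bounded subset of $O$. Using \eqref{eq_local} with $q=1$ and $\kappa=0$, and the bounded
overlap, we find that
\[
\sum_i\|G_i\|_{W^{m,1}(B)}<\infty .
\]
The series thus converges in $W^{m,1}_\loc(\R^n)$. The constraint passes to the limit,
and so does the vanishing of the terms and of their derivatives outside $O$.

The bounded overlap also gives $|\nabla^mG|^q\lesssim\sum_i|\nabla^mG_i|^q$. We
integrate and use \eqref{eq_local} with $b=m$ to obtain
\[
\|\nabla^mG\|_{L^q}^q\lesssim\sum_i\int_{\tom_i}|\nabla^mu-\kappa|^q
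\lesssim\int_O|\nabla^mu-\kappa|^q .
\]
In the periodic case, the construction commutes with integer translations, so $G$ is
periodic. The same computation applies over the unit cell, with the sum restricted to
one index in each $\Z^n$-orbit. The mean of $G$ is the sum of $\int G_i$ over these
indices, which is zero.
\end{proof}

\section{Pointwise bounds}
\label{sec_pointwise}

\subsection{Cancellation of the corrections}

We first show that $\nabla^m\tu$ is a convex combination of local averages of
$\nabla^mu$, up to an error of relative size $t$.

\begin{lemma}[Cancellation]
\label{lem_cancellation}
The field $\tu$ is smooth in $O$. For all $j$, $x\in\omega_j$ and $\kappa\in V_m$,
\begin{equation}
\label{eq_cancellation}
\Big|\nabla^m\tu(x)-\sum_i\psi_i(x)\,(\varphi_i*\nabla^mu)(x)\Big|
\le C_1\,t\fint_{B(x,4h_j)}|\nabla^mu-\kappa| ,
\end{equation}
where $C_1$ does not depend on $t$.
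\end{lemma}

\begin{proof}
We work in $\omega_j$. All sums run over the boundedly many $i$ with
$\omega_i\cap\omega_j\ne\emptyset$. Set $w_i:=H_i-H_j=(E_i-E_j)*u$. Since
$\sum_i\psi_i=1$, we have $\sum_i\psi_iH_i=H_j+\sum_i\psi_iw_i$. Then \eqref{eq_PH}
gives
\begin{equation}
\label{eq_representation}
\tu=\varphi_j*u-\sum_iP(\partial)(\psi_iw_i),
\qquad
P(\partial)w_i=(\varphi_j-\varphi_i)*u .
\end{equation}

The kernel defining $w_i$ is
\[
E_i-E_j=h_j^{s-n}\big(E_{\ell_i/\ell_j}-E\big)(\cdot/h_j).
\]
By \eqref{eq_whitney}, the ratio $\ell_i/\ell_j$ takes at most five values. Hence, by
\eqref{eq_smooth_difference}, this kernel is smooth, is supported in $B(0,4h_j)$, and
satisfies $|\nabla^b(E_i-E_j)|\lesssim h_j^{s-n-b}$ for $0\le b\le s+m$. In particular,
$w_i$ is smooth, and so is $\tu$.

The kernel also annihilates polynomials of degree at most $m$. Taking the polynomial
$\pi$ of \eqref{eq_poincare} for the ball $B(x,4h_j)\subset\tom_j$, we obtain
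\begin{equation}
\label{eq_w}
|\nabla^bw_i(x)|\lesssim h_j^{s-b}\fint_{B(x,4h_j)}|u-\pi|
\lesssim h_j^{s+m-b}\fint_{B(x,4h_j)}|\nabla^mu-\kappa| .
\end{equation}

We now apply $\nabla^m$ to the first identity in \eqref{eq_representation} and expand
by the Leibniz rule. The terms in which no derivative falls on $\psi_i$ add up to
\[
\varphi_j*\nabla^mu-\sum_i\psi_i\,(\varphi_j-\varphi_i)*\nabla^mu
=\sum_i\psi_i\,(\varphi_i*\nabla^mu).
\]
Since $P$ is homogeneous of degree $s$, every other term is bounded by a constant times
$|\nabla^a\psi_i|\,|\nabla^{s+m-a}w_i|$ for some $1\le a\le s+m$. By
\eqref{eq_partition}, \eqref{eq_whitney} and \eqref{eq_w},
\[
|\nabla^a\psi_i(x)|\,|\nabla^{s+m-a}w_i(x)|
\lesssim\Big(\frac{h_j}{\ell_j}\Big)^a\fint_{B(x,4h_j)}|\nabla^mu-\kappa| .
\]
As $(h_j/\ell_j)^a=t^a\le t$, this proves \eqref{eq_cancellation}.
\end{proof}

\begin{proof}[Proof of the second part of Theorem~\ref{thm_reconstruction}]
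We choose $t:=\min\{1/4,\eps/(2C_1)\}$, and from now on constants may depend on $t$.
Fix $\kappa\in K$ and $x\in\omega_j$. Write $\nabla^mu=g+g'$, where $g$ is the
nearest-point projection of $\nabla^mu$ onto $K$. Then $|g'|=f:=\dist(\nabla^mu,K)$ and
$|g-\kappa|\le\diam K$.

Let $i$ be such that $\psi_i(x)\ne0$. By Lemma~\ref{lem_parametrix}(c),
\[
\varphi_i*\nabla^mu=\rho_{h_i}*g+\sigma_{h_i}*(g-\kappa)+\varphi_i*g'
\quad\text{ at }x .
\]
The first term belongs to $K$ by convexity. The second has norm at most
$(\eps/2)\diam K$. The third is bounded by a constant times the average of $f$ over
$B(x,4h_j)$, because $h_j/4\le h_i\le4h_j$.

The function $\dist(\cdot,K)$ is convex and $1$-Lipschitz, and
$|\nabla^mu-\kappa|\le f+\diam K$. Lemma~\ref{lem_cancellation} therefore gives
\[
\dist(\nabla^m\tu(x),K)\le\Big(\frac\eps2+C_1t\Big)\diam K+C\fint_{B(x,4h_j)}f .
\]
By \eqref{eq_whitney}, we have $t\,d(x)/11\le4h_j\le d(x)/2$. The last average is thus
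at most a constant times the average of $f$ over $B(x,d(x)/2)$, and
\eqref{eq_pointwise} follows.
\end{proof}

\subsection{Truncation}

It remains to apply the reconstruction to the set where the maximal function is large.

\begin{proof}[Proof of Theorem~\ref{thm_truncation}]
The set $O$ is open, and $|O|\lesssim e/\lambda$ by \eqref{eq_weak}. In particular,
$O\neq\R^n$ in all cases. Almost everywhere in $\Omega\setminus O$, we have
$f\le Mf\le2\lambda$. If $O$ is empty, we can therefore take $\tu:=u$.

Otherwise, we note that $|\nabla^mu|\le f+\max_{\kappa\in K}|\kappa|$ is integrable on
the bounded subsets of $\Omega$. We may thus apply Theorem~\ref{thm_reconstruction} in
$O$ and set $\tu:=u-G$ in $\Omega$. This field is $\CA$-free and satisfies
\eqref{eq_lusin}, as well as the last two assertions of the theorem. Estimate
\eqref{eq_Lq} is \eqref{eq_G_Lq} with any $\kappa\in K$. Since $\nabla^mG=0$ a.e.
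outside $O$, estimate \eqref{eq_uniform} holds a.e. in $\Omega\setminus O$.

Now let $x\in O$, and let $z\notin O$ satisfy $|x-z|=d(x)$. If $z\in\Omega$, then
$Mf(z)\le2\lambda$, so that
\[
\fint_{B(x,d(x)/2)}f\le4^n\fint_{B(x,2d(x))}f\le2\cdot4^n\lambda .
\]
If $z\notin\Omega$, then $d(x)\ge\dist(x,\partial\Omega)$. Splitting $f$ at the level
$\lambda$ gives
\[
\fint_{B(x,d(x)/2)}f\lesssim\lambda+e\,\dist(x,\partial\Omega)^{-n} .
\]
In both cases, \eqref{eq_uniform} follows from \eqref{eq_pointwise}.
\end{proof}

\subsection{Consequences}

We now derive the four corollaries.

\begin{proof}[Proof of Corollary~\ref{cor_ball}]
Let $I$ be the integral on the right-hand side of the claimed estimate, and let $K$ be
the closed ball of $V_m$ with centre $0$ and radius $\lambda$. We apply
Theorem~\ref{thm_truncation} with the tolerance $\eps/4$ and the level
$\eps\lambda/(2C)$, where $C$ is the constant of \eqref{eq_uniform} for that tolerance.
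Here $f=(|\nabla^mu|-\lambda)_+$, so $e\le\lambda^{1-q}I$, and \eqref{eq_weak} gives
$\lambda^q|O|\lesssim I$. By \eqref{eq_uniform}, $|\nabla^m\tu|\le(1+\eps)\lambda$. By
\eqref{eq_Lq},
\[
\|\nabla^m(u-\tu)\|_{L^q}^q\lesssim\int_O(f+2\lambda)^q\lesssim I+\lambda^q|O|\lesssim I .
\]
The periodic case with $O=\R^n$ is left. There $\lambda^q=\lambda^q|O|\lesssim I$ and
$\|\nabla^mu\|_{L^q}^q\le\lambda^q+I$, so we can take $\tu:=0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_muller}]
For each integer $l\ge2$, let $C_l$ be the constant of \eqref{eq_uniform} for
$\eps=1/l$, and let $\lambda_l:=1/(lC_l)$. Consider Theorem~\ref{thm_truncation} for
$u_j$ with these parameters. For fixed $l$, the associated quantities $e_j$ and $|O_j|$
tend to zero as $j\to\infty$, and so does the right-hand side of \eqref{eq_Lq} for
$q=1$. Hence there is $j_l$ such that, for $j\ge j_l$, the theorem applies and gives
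\[
|O_j|+\|\nabla^m(u_j-\tu_j)\|_{L^1(\Omega)}\le\frac1l,
\qquad
\dist(\nabla^m\tu_j,K)\le\frac{\diam K+1+\dist(\cdot,\partial\Omega)^{-n}}{l} .
\]
We may assume that $j_l$ is strictly increasing. We use the parameters of index $l$ for
$j_l\le j<j_{l+1}$, and set $\tu_j:=u_j$ for $j<j_2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_hull}]
Let $u_j\in\mathcal S(z)$ satisfy $\int\dist(u_j,K)\to0$. We apply
Corollary~\ref{cor_muller} with $m=0$ and the set $\conv K$. The fields $\tu_j$ have
mean $z$, approach $\conv K$ uniformly, and satisfy $\int\dist(\tu_j,K)\to0$. Let $w_j$
be a mollification of $\tu_j$ by a nonnegative kernel, with
$\|w_j-\tu_j\|_{L^1}\le1/j$. It belongs to $\mathcal S(z)$ and has the same two
convergence properties.

For large $j$, the $w_j$ are uniformly bounded. Thus $\int\dist(w_j,K)^q\to0$ and
$K^{(1)}\subset K^{(q)}$. The reverse inclusion follows from H\"older's inequality.
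Finally, the $w_j$ approach $K$ in measure, so that
$g(z)\le\limsup_j\int g(w_j)\le\max_Kg$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_potential}]
Let $B(\xi)$ be the symbol of $\CB$ and $k$ its order. Lemma~\ref{lem_algebra} applied
to $B^T$ provides $p$, $P_0$ and $Q$ with $B^TP_0=0$ and $P_0=pI+QB^T$. Since $P_0$ is
symmetric, transposition gives $P_0B=0$ and $P_0=pI+BQ^T$. Set
\[
A:=P_0,\qquad P:=pI-A=-BQ^T .
\]
Then $AP=0$, and $P(\partial)=p(\partial)$ on $\CA$-free fields. Moreover, $u=\CB v$ is
$\CA$-free. The proof of Theorem~\ref{thm_truncation} therefore applies with this pair
$(p,P)$.

We have $G_i=-\CB v_i$ with $v_i:=Q^T(\partial)(\psi_iH_i)$. The operator
$Q^T(\partial)$ is homogeneous of order $s-k\le s-1$, so \eqref{eq_partition} and
\eqref{eq_scaling} give $\|v_i\|_{L^1}\lesssim\ell_i^k\|u\|_{L^1(\tom_i)}$. As in
Section~\ref{sec_equilibration}, the series $\sum_iv_i$ converges in $L^1_\loc(\R^n)$,
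and its sum vanishes a.e. outside $O$. The field $\widetilde v:=v+\sum_iv_i$ satisfies
$\CB\widetilde v=u-G=\tu$.
\end{proof}

\section{Necessity}
\label{sec_necessity}

The idea is to test the reconstruction on plane waves that concentrate on a hyperplane.

\begin{proof}[Proof of Theorem~\ref{thm_necessity}]
That (a) implies (b) is Theorem~\ref{thm_reconstruction} with $m=0$ and $K=\{0\}$.
Conversely, assume (b) and let $O$ be the unit ball, so that $d(x)=1-|x|$. Fix a unit
vector $\xi_0$ and a vector $w\in\ker A(\xi_0)$. For $\tau>0$, the field
\[
u_\tau(x):=\frac1{2\tau}\mathbf 1_{\{|x\cdot\xi_0|<\tau\}}\,w
\]
is $\CA$-free. Let $\tu_\tau$ be the field provided by (b).

For $x\in O$, the average of $|u_\tau|$ over $B(x,d(x)/2)$ is at most $C(n)|w|/d(x)$.
If $|x\cdot\xi_0|\ge d(x)$, this average vanishes unless $\tau>|x\cdot\xi_0|/2$, in
which case it is at most $|w|/|x\cdot\xi_0|$. Consequently,
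\[
|\tu_\tau(x)|\le\frac{C|w|}{\max\{d(x),|x\cdot\xi_0|\}}
\le\frac{C|w|}{(1-|x|)^{1/2}\,|x\cdot\xi_0|^{1/2}}
\qquad\text{for a.e. }x\in O .
\]
In polar coordinates, one sees that the right-hand side is integrable over $O$. By the
Dunford--Pettis theorem, $\tu_\tau$ converges weakly in $L^1(O)$ along a sequence
$\tau\to0$. Let $g$ be the limit, extended by zero.

The difference $u_\tau-\tu_\tau$ is $\CA$-free and vanishes outside $O$. Its Fourier
transform at any $\xi\in\R^n$ is therefore annihilated by $A(\xi)$. We take
$\xi=T\xi_0+\eta$, with $T>0$, $\eta\perp\xi_0$ and $|\eta|\le1$, and let $\tau\to0$.
This gives
\[
A(T\xi_0+\eta)\big(\chi(\eta)\,w-\widehat g(T\xi_0+\eta)\big)=0,
\qquad
\chi(\eta):=\int_{O\cap\xi_0^\perp}\cos(\eta\cdot y)\,dy>0 .
\]
Taking real parts and using homogeneity, we find that
\[
w-\frac{\operatorname{Re}\widehat g(T\xi_0+\eta)}{\chi(\eta)}\in\ker A(\xi_0+\eta/T).
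\]
By the Riemann--Lebesgue lemma, this vector tends to $w$ as $T\to\infty$. We apply this
to each element of a basis of $\ker A(\xi_0)$. Linear independence is stable under
small perturbations, so for each admissible $\eta$,
\begin{equation}
\label{eq_dimension}
\dim\ker A(\xi_0+\eta/T)\ge\dim\ker A(\xi_0)\qquad\text{for all large }T .
\end{equation}

Let $\varrho$ be the maximal rank of $A(\xi)$ for real $\xi$. Some minor of order
$\varrho$ is a nonzero homogeneous polynomial. By density and homogeneity, we can choose
$\eta\perp\xi_0$ with $|\eta|\le1$ such that this minor does not vanish at $\xi_0+\eta$.
It then has finitely many zeros on the line $\xi_0+\R\eta$, so $A(\xi_0+\eta/T)$ has
rank $\varrho$ for large $T$. By \eqref{eq_dimension}, $A(\xi_0)$ has rank $\varrho$ as
well. Since $\xi_0$ was arbitrary, (a) holds.
\end{proof}

\section{Examples}
\label{sec_examples}

\subsection{Divergence-free fields}

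For $\CA=\ddiv$ and $n=3$, Lemma~\ref{lem_algebra} gives $p(\partial)=\Delta$ and
$P(\partial)=-\curl\curl$. Then $G_i=-\curl\curl(\psi_iH_i)$ is the curl of a field
supported in one patch, as in \eqref{eq_maxwell_splitting}. For $m=0$,
Corollary~\ref{cor_ball} recovers the divergence-free case of \cite{Schiffer}, with the
level $(1+\eps)\lambda$ in place of $C\lambda$.

\subsection{Symmetric stresses}

Let $V$ be the space of symmetric $n\times n$ matrices and $\CA=\ddiv$. The symbol
$S\mapsto S\xi$ is onto $\R^n$ for every $\xi\ne0$, so $\CA$ has constant rank. The
truncation of \cite{BGS} thus holds in every dimension, together with its Lipschitz
counterpart. By Corollary~\ref{cor_muller}, periodic equilibrated stresses that approach
a compact convex yield set in the mean can be modified on small sets so as to approach
it uniformly.

\subsection{The boundary term}

Let $\CA=\Delta$, $m=0$, $K=\{0\}$, and let $\Omega$ be a ball. A compactly supported
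harmonic function on $\R^n$ vanishes, so $\tu=u$ in Theorem~\ref{thm_truncation}.
Integrable harmonic functions on a ball may be unbounded. The term containing
$\dist(x,\partial\Omega)$ in \eqref{eq_uniform} therefore cannot be removed in general.

\subsection{An operator of non-constant rank}
\label{sec_nonconstant}

Let $n=2$ and $\CA u=(\partial_2u_1,\partial_1u_2)$. The rank of the symbol drops on the
coordinate axes, so property (b) of Theorem~\ref{thm_necessity} fails. However, periodic
$\CA$-free fields have the form $(u_1(x_1),u_2(x_2))$. Clipping each component to
$[-\lambda,\lambda]$ preserves the constraint and changes $u$ only where $|u|>\lambda$.
A global truncation can thus exist without a local reconstruction.

\end{document}
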